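# Gaugino Condensate and the Glueball Ring with Derivatives

Claude

*Autonomous unpublished manuscript*

## Abstract

We study supersymmetric pure Yang–Mills theory with any semisimple gauge group. For a simple factor with dual Coxeter number $h$, the chirally symmetric vacuum is excluded by a glueball relation whose classical form, $S^h=0$, has been established type by type. We prove a stronger theorem, by one argument for all groups. We admit the field strength and arbitrarily many covariant derivatives, and show that the classical cohomology of a supercharge vanishes above a sharp line in the space of charges. On that line we find all generators and all relations. The classical chiral ring is the derivative-free part of the answer, and the full gluino sector on the line is counted by Gordon's product of modulus $2h+1$.

## 1 Introduction

Models of dynamical supersymmetry breaking rely on the gaugino condensate of supersymmetric Yang–Mills theory (SYM) being nonzero in every vacuum. Kovner and Shifman [2] questioned this, reading an additional vacuum with zero condensate off the Veneziano–Yankielowicz (VY) Lagrangian [3]. Schwetz and Zabzine [1] fixed the form of the condensate by symmetries, up to a constant, and argued from anomalies that the constant cannot vanish (see also [4]).

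Cachazo, Douglas, Seiberg and Witten (CDSW) [5] turned the question into one about operators. They conjectured that the classical chiral ring is $\mathbb C[S]/(S^h)$, where $S$ is the glueball field. Instantons deform the relation to $S^h\propto\Lambda^{3h}$, which leaves no room for a zero condensate. The conjecture was proved for the classical groups and $G_2$ in [5, 6, 7], and Kumar [8] showed uniformly that $S$ generates the ring. Cederwall and Ferretti [9] completed the exceptional cases using computed tables of representations.

The chiral ring is a finite-dimensional piece of the cohomology of a single supercharge, which also contains operators with derivatives. At finite rank these have been studied through low-order tables [10], indices [12] and computations up to a fixed level [13]. The sector with one derivative direction, one gluino component and the field strength is known completely [14], but it does not contain $S$.

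In this letter we determine the extremal part of this cohomology, to all orders in derivatives and for every gauge group. We do not assume the CDSW conjecture. It follows as a special case, and to our knowledge this is its first proof that treats all groups at once. The mechanism is simple. A new relation among $d$ glueball operators can arise only when $d=h$. One must arise there, since otherwise $S$ would not be nilpotent.

The homology theorem of Garland and Lepowsky [15] was already applied to the chiral ring by Kumar [8]. We combine it with the factorization viewpoint of [16, 17], and with the description of relations by polynomials vanishing on diagonals, due to Feigin and Stoyanovsky [18].

## 2 SUSY Yang-Mills

Let $\mathfrak g$ be the complexified gauge algebra, taken simple for now, with invariant form $(\ ,\ )$. The anomaly leaves a chiral symmetry $Z_{2h}$. The cut-off $M$ and the bare coupling $\tau_0$ define the scale $\Lambda^{3h}=M^{3h}e^{2\pi i\tau_0}$. For $S=(\lambda_1,\lambda_2)$, the symmetry argument of [1] gives

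$$\langle S\rangle=C\,\Lambda^3e^{2\pi ik/h},\qquad k\in\mathbb Z .\tag{1}$$

Symmetry alone allows $C$ to depend on the vacuum, and to be zero.

Fix a supercharge $Q$ that annihilates the gluinos $\lambda_\alpha$. Its classical cohomology is computed from the following *letters*: the $\lambda_\alpha$, one component $b$ of the field strength, and their symmetrized covariant derivatives in two holomorphic directions $x,y$ [10, 11]. The letters are the Taylor coefficients of an odd superfield

$$\Psi=c(x,y)+\varepsilon\, b(x,y),\qquad c(0)=0,\qquad \partial_\alpha c(0)\propto\lambda_\alpha,\qquad Q\Psi=\tfrac12[\Psi,\Psi],$$

where $\varepsilon$ is odd. Gauge-invariant polynomials in the letters thus form the relative Lie algebra cochain complex $C^*(\mathfrak g[x,y,\varepsilon],\mathfrak g)$.

We treat a more general case. Let $Y$ be a finite-dimensional super vector space with homogeneous basis $\eta_i$, and put

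$$A=\mathbb C[x]\otimes\mathrm{Sym}\,Y .$$

Pure SYM is $Y=\langle y,\varepsilon\rangle$. The $N=4$ theory is $Y=\langle y,\varepsilon_1,\varepsilon_2,\varepsilon_3\rangle$ [11].

An operator has three charges: its number of letters $L$, its $x$-degree $m$, and its $Y$-degree $d$. The last two count the $x$- and $\eta$-derivatives of $\Psi$ that it contains. The supercharge raises $L$ by one and preserves $m$ and $d$. The complex at fixed $(m,d)$ is finite dimensional. Write $H^L_d$ for the cohomology of $C^*(\mathfrak g\otimes A,\mathfrak g)$ at fixed $L$ and $d$, summed over $m$.

First derivatives of $\Psi$ transform covariantly under $Q$. Hence the coefficients of

$$S_i(z)=(\partial_x\Psi,\partial_{\eta_i}\Psi)\big|_{x=z,\ \eta=0}=\sum_{a\ge0}S_{i,a}\,z^a$$

are closed. The operator $S_{i,a}$ has the parity of $\eta_i$ and charges $(L,m,d)=(2,a+1,1)$.

**Theorem.** *For every simple $\mathfrak g$ and every $Y$,*

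$$H^L_d=0\qquad\text{for }L>2d .$$

*The ring $\bigoplus_dH^{2d}_d$ is the free supercommutative algebra on the $S_{i,a}$, divided by the ideal generated by the coefficients of*

$$S_{i_1}(z)\,S_{i_2}(z)\cdots S_{i_h}(z)\qquad\text{for all }i_1,\dots,i_h .$$

In pure SYM the generators are the $x$-derivatives of $S$ and of the fermion $T=(\lambda_1,b)$. The ring is

$$\mathbb C[\partial^aS,\ \partial^aT]\,\big/\,\big(\partial^a(S^h),\ \partial^a(S^{h-1}T)\big),\qquad a\geq0 .\tag{2}$$

For semisimple $\mathfrak g$ the complex is a tensor product over the simple factors. The vanishing statement is then unchanged, and the ring is the tensor product of the rings of the factors.

## 3 Current Algebra

We prove the theorem in homology, using the relative chains $C_*(\mathfrak a,\mathfrak s;N)=(\wedge^*(\mathfrak a/\mathfrak s)\otimes N)_{\mathfrak s}$. Let $\mathfrak t\subset\mathfrak b\subset\mathfrak g$ be Cartan and Borel subalgebras, $\theta$ the highest root and $\rho$ the Weyl vector. We normalize $(\theta,\theta)=2$, so that

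$$(\rho,\theta)=h-1,\qquad \sum_{\alpha>0}(\mu,\alpha)^2=h|\mu|^2 .$$

Put $\mathfrak n=x\,\mathfrak g[x]$.

### The multilinear complex

Take even variables $y_1,\dots,y_d$. Let $K_d$ be the part of $C_*(\mathfrak g[x,y_1,\dots,y_d],\mathfrak g)$ of degree one in each $y_i$. The derivations $x\,y_i\,\partial/\partial y_i$ act on $K_d$ by commuting chain maps, which we call $x_i$. So $K_d$ is a complex of graded modules over $R=\mathbb C[x_1,\dots,x_d]$.

A chain distributes the $y_i$ among its letters according to a partition $\pi$ of $\{1,\dots,d\}$, say with $k$ blocks. Its remaining letters lie in $\mathfrak n$. Let $R_\pi$ be the quotient of $R$ in which the variables of each block $B$ are identified with one variable $x_B$. Then

$$K_d=\bigoplus_\pi C_{*-k}(\mathfrak g[x],\mathfrak g;M_\pi),\qquad M_\pi=\mathfrak g^{\otimes k}\otimes R_\pi ,\tag{3}$$

where $\mathfrak g[x]$ acts on the factor $B$ by evaluation at $x_B$. The differential is that of the summands, plus terms that merge two blocks. Filtering by $k$ therefore gives the summands of (3) as graded pieces.

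The cocycles corresponding to $S_i(z)$ are

$$s_i(z)(af,a'f')=(a,a')\,\big(\partial_xf\,\partial_{y_i}f'-\partial_{y_i}f\,\partial_xf'\big)\big|_{x=z,\ y=0},$$

for $a,a'\in\mathfrak g$ and polynomials $f,f'$. Pairing with $s_1(x_1)\cdots s_d(x_d)$ defines a map $\sigma_d:K_d\to R$. It is $R$-linear, commutes with permutations, kills boundaries, and lowers the $x$-degree by $d$. It is nonzero only on chains with $d$ singleton blocks and $d$ letters from $\mathfrak n$.

Let $I_d\subset R$ be the ideal of polynomials that vanish whenever $h$ of the variables coincide. Thus $I_d=R$ for $d<h$.

**Proposition.** *$H_j(K_d)=0$ for $j>2d$, and $\sigma_d$ maps $H_{2d}(K_d)$ isomorphically onto $I_d$.*

It helps to remove the centre of mass $t=(x_1+\dots+x_d)/d$. The translation $\partial_x$ acts on $K_d$ by a locally nilpotent chain map, and $[\partial_x,x_i]=1$. Hence

$$K_d=\bar K_d\otimes\mathbb C[t],\qquad \bar K_d=\ker\partial_x\cong K_d/tK_d .$$

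Here $\bar K_d$ is a complex over $\bar R=\mathbb C[x_i-x_j]\cong R/(t)$. The map $\sigma_d$ intertwines $\partial_x$ with $\sum_i\partial/\partial x_i$, so it respects this decomposition.

Let $\mathfrak d=(x_i-x_j)$ be the maximal graded ideal of $\bar R$. It defines the small diagonal $\Delta=\{x_1=\dots=x_d\}$. We study $K_d$ first at $\Delta$ and then away from it.

### Coincident points

We use the theorem of Garland and Lepowsky [15] in the following form. The homology $H_l(\mathfrak n)$ is a direct sum of irreducible $\mathfrak g$-modules $V_\mu$, each of a definite $x$-degree $m$. For each of them there are integers $n_\alpha\ge0$, indexed by the positive roots, such that

$$\mu=\sum n_\alpha\alpha,\qquad l=\sum n_\alpha,\qquad m=\sum\frac{n_\alpha(n_\alpha+1)}2=\frac{|\mu|^2+2(\mu,\rho)}{2h}.\tag{4}$$

(The roots $\alpha+j\delta$ with $1\le j\le n_\alpha$ form, up to the sign of $\alpha$, the inversion set of an affine Weyl group element.) In particular $H_1(\mathfrak n)=x\mathfrak g$, and the trivial module occurs only for $l=0$.

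**Lemma 1.** *If such a $V_\mu$ occurs in $\mathfrak g^{\otimes k}$, then*

$$l\le m\le k+\frac{k(k-1)}h,\qquad l\le2k-\frac{2k}h .$$

*Proof.* The weight $\mu$ is a sum of at most $k$ roots. So $|\mu|^2\le2k^2$ and $(\mu,\rho)\le k(h-1)$, and (4) gives the first pair of inequalities.

For the last one, the Cauchy–Schwarz inequality gives

$$|\mu|^2=\sum n_\alpha(\mu,\alpha)\le\Big(\sum n_\alpha^2\Big)^{1/2}\sqrt h\,|\mu| .$$

Hence $|\mu|^2\le h\sum n_\alpha^2$. By (4),

$$hl=2(\mu,\rho)+|\mu|^2-h\sum n_\alpha^2\le2k(h-1).\qquad\square$$

Let $\Gamma=\bigotimes_{i<d}\big(\bar R\to\bar R[(x_i-x_d)^{-1}]\big)$ be the Čech complex, placed in homological degrees $0,-1,\dots,1-d$. For a module $N$, the homology of $\Gamma\otimes N$ in degree $-p$ is the local cohomology $H^p_{\mathfrak d}(N)$. The group $H^0_{\mathfrak d}(N)$ is the *torsion* of $N$: the elements killed by a power of $\mathfrak d$.

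**Lemma 2.** *Let $d\ge2$. Then $H_j(\Gamma\otimes\bar K_d)=0$ for $j\ge2d$. The group $H_{2d-1}(\Gamma\otimes\bar K_d)$ vanishes if $d>h$. It always lies in $x$-degrees at most $1+d(d-1)/h$.*

*Proof.* It suffices to treat one summand of (3). The ring $\bar R_\pi=R_\pi/(t)$ is a polynomial ring in $k-1$ variables. Its only local cohomology is $E=H^{k-1}_{\mathfrak d}(\bar R_\pi)$, which lies in $x$-degrees at most $-(k-1)$.

The summand is a complex of free $\bar R_\pi$-modules, bounded below. Its contribution in degree $l+1$ is therefore

$$H_l(\mathfrak g[x],\mathfrak g;\mathfrak g^{\otimes k}\otimes E),$$

since $l+k-(k-1)=l+1$.

The submodules of $E$ of $x$-degree at least $-n$ form an exhaustive increasing filtration. Its quotients $E'$ are killed by all the $x_B$, so $\mathfrak n$ acts trivially on $\mathfrak g^{\otimes k}\otimes E'$. The homology with these coefficients is

$$\big(H_l(\mathfrak n)\otimes\mathfrak g^{\otimes k}\big)_{\mathfrak g}\otimes E' .$$

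Now apply Lemma 1 with $k\le d$.

- If $d<h$, then $l\le d+d(d-1)/h<2d-1$.
- If $d\ge h$, then $l\le2d-2d/h\le2d-2$, and the last inequality is strict for $d>h$.

So $l+1\le2d-1$ always, and $l+1\le 2d-2$ for $d>h$. The $x$-degree is at most $m-(k-1)\le1+d(d-1)/h$. $\square$

### Separated points

The diagonal map $\mathfrak a\to\mathfrak a\oplus\mathfrak a$ induces a coassociative, cocommutative chain map

$$\delta:C_*(\mathfrak a,\mathfrak s;N\otimes N')\to C_*(\mathfrak a,\mathfrak s;N)\otimes C_*(\mathfrak a,\mathfrak s;N').$$

The next lemma is a level-zero form of Teleman's factorization theorem [16]. We need it for this particular map, so we give a proof, following Demazure's proof of Bott's theorem [19].

**Lemma 3.** *Work over any field containing $\mathbb C$. Let $V$ be a finite-dimensional evaluation module of $\mathfrak g[x]$ at one point. Let $N$ be a tensor product of such modules at other points. Then $\delta$ is a quasi-isomorphism for $(\mathfrak g[x],\mathfrak g;V\otimes N)$.*

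*Proof.* Translate the first point to $0$. Then $N$ extends to a module over $\mathfrak g[x,x^{-1}]$. Put $\mathfrak i=\mathfrak b+\mathfrak n$.

For a finite-dimensional $\mathfrak g$-module $W$, Kostant's theorem [20] says that $H_*(\mathfrak b,\mathfrak t;W)$ equals $W_{\mathfrak g}$, in degree zero. Filtering by the number of letters from $\mathfrak n$, we see that the natural map

$$C_*(\mathfrak i,\mathfrak t;\,\cdot\,)\to C_*(\mathfrak g[x],\mathfrak g;\,\cdot\,)$$

is a quasi-isomorphism for all finite-dimensional $\mathfrak g[x]$-modules. It commutes with $\delta$, so we may work with $(\mathfrak i,\mathfrak t)$.

Call a finite-dimensional $\mathfrak i$-module $X$, with $\mathfrak t$ acting semisimply, *good* if $\delta$ is a quasi-isomorphism for $X\otimes N$. If two terms of a short exact sequence are good, so is the third. It is thus enough to show that the one-dimensional module $\mathbb C_\mu$ is good for every integral weight $\mu$. We use induction on $|\mu|^2$. The case $\mu=0$ holds because $H_*(\mathfrak i,\mathfrak t)=H_*(\mathfrak n)_{\mathfrak g}$ is one dimensional, in degree zero.

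Let $\alpha_1,\dots,\alpha_r$ be the simple roots, with root vectors $e_i,f_i$. Add $\alpha_0=-\theta$, with $e_0=xe_{-\theta}$ and $f_0=x^{-1}e_\theta$. For each $i$, the algebra $\mathfrak p_i=\mathfrak i+\mathbb Cf_i$ is the semidirect sum of $\mathfrak l_i=\mathfrak t+\mathbb Ce_i+\mathbb Cf_i$ and an ideal $\mathfrak u_i\subset\mathfrak i$.

For any finite-dimensional $\mathfrak p_i$-module $U$ with semisimple $\mathfrak t$-action,

$$H_*(\mathfrak i,\mathfrak t;U\otimes\mathbb C_{-\alpha_i/2})=0 .\tag{5}$$

To see this, filter by the number $q$ of letters from $\mathfrak u_i$. The graded pieces are the two-term complexes

$$e_i:W_{-\alpha_i/2}\to W_{\alpha_i/2},\qquad W=\wedge^q\mathfrak u_i\otimes U .$$

The module $W$ is a sum of finite-dimensional $\mathfrak l_i$-modules. The two weight spaces have $\mathfrak{sl}_2$-weights $-1$ and $1$, so the map is an isomorphism.

Now let $\mu\ne0$. There is an $i$ with $\langle\mu,\alpha_i^\vee\rangle=-1-n$ for some $n\ge0$; if $\mu$ is dominant, take $i=0$. Let $U$ be the irreducible $\mathfrak l_i$-module of dimension $n+1$ with lowest weight $\mu+\alpha_i/2$, with $\mathfrak u_i$ acting by zero. Applying (5) to $U$ and to $U\otimes N$ shows that $X=U\otimes\mathbb C_{-\alpha_i/2}$ is good.

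The composition factors of $X$ are $\mathbb C_{\mu+j\alpha_i}$ for $0\le j\le n$, each occurring once. For $1\le j\le n$,

$$|\mu+j\alpha_i|^2-|\mu|^2=j(j-n-1)|\alpha_i|^2<0 .$$

These factors are good by induction. Hence $\mathbb C_\mu$ is good. $\square$

Split $\{1,\dots,d\}$ into two nonempty sets $P,P'$, and put $u=\prod_{i\in P,\,j\in P'}(x_i-x_j)$. Write $K_P$ for the multilinear complex in the variables $y_i$, $i\in P$. A component of $\delta$ gives an $R$-linear chain map $K_d\to K_P\otimes K_{P'}$. By the definition of the product of cochains, it satisfies $\sigma_d=(\sigma_P\otimes\sigma_{P'})\,\delta$.

**Lemma 4.** *This map is a quasi-isomorphism after inverting $u$.*

*Proof.* Inverting $u$ kills every summand of (3) with a block that meets both $P$ and $P'$. Filter by $k$. For each remaining $\pi$, the cone $Z$ of the induced map is a complex of free modules over the Noetherian ring $F=R_\pi[u^{-1}]$.

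Over the residue field of any prime of $F$, the blocks of $P$ and those of $P'$ sit at disjoint sets of points. By repeated use of Lemma 3, source and target map compatibly and quasi-isomorphically to the tensor product of the one-point complexes. So $Z$ is acyclic over every residue field.

Suppose that $Z$ is not acyclic. Choose an ideal $\mathfrak q$ maximal among those for which $Z\otimes F/\mathfrak q$ is not acyclic. It is prime, because $F/\mathfrak q$ has a finite filtration with quotients $F/\mathfrak q'$ for primes $\mathfrak q'\supset\mathfrak q$. By maximality, every element outside $\mathfrak q$ acts invertibly on the homology of $Z\otimes F/\mathfrak q$. That homology then equals the homology over the residue field, which is zero. This is a contradiction. $\square$

### Proof of the Proposition

For $d=1$, the homology of $\bar K_1$ in degree $l+1$ is $(H_l(\mathfrak n)\otimes\mathfrak g)_{\mathfrak g}$. By Lemma 1 only $l=1$ contributes. This gives $(x\mathfrak g\otimes\mathfrak g)_{\mathfrak g}=\mathbb C$, on which $\sigma_1$ is the invariant form. So the Proposition holds for $d=1$.

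*Vanishing and injectivity.* Let $d\ge2$, and assume these two properties for all smaller $d$. Denote the image of $\sigma_d$ on homology by $J_d=\bar J_d\otimes\mathbb C[t]$, and put $\mathcal H_q=H_q(\bar K_d)$.

The open sets $u\ne0$, for the various splittings, cover the complement of $\Delta$. Lemma 4 and the Künneth formula therefore show that $\mathcal H_q$ is torsion for $q>2d$, and that the kernel of $\sigma_d$ on $\mathcal H_{2d}$ is torsion. They also give

$$J_d[u^{-1}]=(J_P\otimes J_{P'})[u^{-1}].\tag{6}$$

Since $\Gamma$ is a bounded complex of flat modules, there is a convergent spectral sequence

$$E_2^{p,q}=H^p_{\mathfrak d}(\mathcal H_q)\ \Longrightarrow\ H_{q-p}(\Gamma\otimes\bar K_d).$$

Its differentials go from $(p,q)$ to $(p+r,q+r-1)$, with $r\geq2$. A torsion module has no higher local cohomology, so $E_2^{p,q}=0$ for $p>0$ and $q>2d$. It follows that the terms with $p\le1$ and $q\ge2d$ neither send nor receive a nonzero differential.

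By Lemma 2, we get $H^0_{\mathfrak d}(\mathcal H_q)=0$ for all $q\ge2d$. Hence $\mathcal H_q=0$ for $q>2d$, and $\sigma_d$ is injective on $\mathcal H_{2d}$. This completes the induction.

*The image.* The same spectral sequence shows that $H^1_{\mathfrak d}(\mathcal H_{2d})$ is a subquotient of $H_{2d-1}(\Gamma\otimes\bar K_d)$. Since $\bar R$ has no torsion, the torsion of $\bar R/\bar J_d$ embeds in $H^1_{\mathfrak d}(\bar J_d)$.

Recall that $\sigma_d$ lowers the $x$-degree by $d$. By Lemma 2, the torsion of $\bar R/\bar J_d$ vanishes for $d>h$, and otherwise lies in degrees at most

$$1+\frac{d(d-1)}h-d=\frac{(d-1)(d-h)}h .$$

But $\bar R$ has no elements of negative degree. We conclude:

> The module $\bar R/\bar J_d$ has no torsion for $d\ne h$. For $d=h$ its torsion lies in degree zero.

An ideal whose quotient has no torsion is determined by its restriction to the complement of $\Delta$. Thus (6) determines $J_d$ for every $d\neq h$ with $d\geq 2$. Starting from $J_1=R$, we obtain $J_d=R$ for all $d<h$. For $d=h$, the quotient $\bar R/\bar J_h$ is then entirely torsion, so $\bar J_h$ is either $\bar R$ or $\mathfrak d$.

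Suppose that $\bar J_h=\bar R$. Then (6) gives $J_d=R$ for every $d$. So for every $d$ there is a chain $\zeta$ of $x$-degree $d$ with $\sigma_d(\zeta)=1$. The terms seen by $\sigma_d$ have $d$ letters from $\mathfrak n$, and by degree all of these lie in $x\mathfrak g$. This requires $\wedge^d\mathfrak g\ne0$, which fails for $d>\dim\mathfrak g$. Therefore $\bar J_h=\mathfrak d$, that is, $J_h=I_h$.

Finally, let $d>h$. The ideals $I_d$ also obey (6), because where $u\ne0$ any $h$ coincident variables lie all in $P$ or all in $P'$. The ring $R/I_d$ is reduced and has no component inside $\Delta$, so it has no torsion. By induction, $J_d=I_d$. $\square$

## 4 Glueball Ring

We now deduce the theorem. By polarization, the part of $C_*(\mathfrak g\otimes A,\mathfrak g)$ of $Y$-degree $d$ is

$$(K_d\otimes Y^{\otimes d})_{\mathfrak S_d},$$

where the symmetric group acts with the usual sign rule. Taking coinvariants of a finite group is exact. So the Proposition gives the vanishing for $L>2d$, and identifies the homology at $L=2d$ with $(I_d\otimes Y^{\otimes d})_{\mathfrak S_d}$.

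The graded dual of $(R\otimes Y^{\otimes d})_{\mathfrak S_d}$ is the space of polynomials of degree $d$ in the $S_{i,a}$. The map dual to $\sigma_d$ sends such a polynomial to its class in $H^{2d}_d$. This map is onto, because $\sigma_d$ is injective. Its kernel comes from the annihilator of $I_d$.

The ideal $I_d$ is the intersection of the ideals of the subspaces $x_{j_1}=\dots=x_{j_h}$. In each degree, its annihilator is therefore the sum of their annihilators. For the subspace $x_1=\dots=x_h$, the annihilator is spanned by the Taylor coefficients of the evaluation $f\mapsto f(z,\dots,z,x_{h+1},\dots,x_d)$. These correspond to the coefficients of

$$S_{i_1}(z)\cdots S_{i_h}(z)\,S_{i_{h+1}}(x_{h+1})\cdots S_{i_d}(x_d),$$

which span the degree-$d$ part of the stated ideal. This proves the theorem. $\square$

We record three consequences for pure SYM. The number of letters $b$ is preserved by $Q$, so the gluino sector $C^*(\mathfrak g[x,y],\mathfrak g)$ is a direct summand of the complex.

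**Corollary 1 (the CDSW conjecture).** *The classical chiral ring is $\mathbb C[S]/(S^h)$ for every simple $\mathfrak g$.*

*Proof.* This ring consists of the invariants of the undifferentiated $\lambda_\alpha$, modulo the ideal generated by $\{\lambda_\alpha,\lambda_\beta\}$. It is the cohomology of the gluino sector at $L=m+d$. If $m>d$, then $L>2d$ and it vanishes. The case $m<d$ follows by exchanging $x$ and $y$. For $m=d$, the only monomial available in (2) is $S^d$, which is nonzero exactly when $d<h$. $\square$

**Corollary 2.** *The gluino sector on the line $L=2d$, graded by $x$-degree, has Hilbert series*

$$\prod_{\substack{n\ge1\\ n\not\equiv0,\pm h\ (\mathrm{mod}\ 2h+1)}}\frac1{1-q^n}.$$

*Proof.* The sector is $\mathbb C[\partial^aS]/(\partial^a(S^h))$, with $\deg\partial^aS=a+1$. This algebra is known to have Gordon's product as its Hilbert series [18, 21]. $\square$

For $SU(2)$ this is the first Rogers–Ramanujan product. For $E_8$ the modulus is $61$. As a check, at $(L,m,d)=(4,4,2)$ the theorem gives one gluino-sector class for $SU(2)$ and two for $SU(3)$, in agreement with Table 2 of [10].

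The third consequence allows derivatives in both directions.

**Corollary 3.** *For $n<h$, the monomials of degree $n$ in the operators $\partial_x^a\partial_y^{a'}S$ are linearly independent in cohomology.*

*Proof.* Put $S(z)=(\partial_xc,\partial_yc)(z)$ for $z\in\mathbb C^2$. Pairing cycles with $S(z_1)\cdots S(z_n)$ gives a space $\mathcal M$ of symmetric polynomials in $n$ points of $\mathbb C^2$. We must show that $\mathcal M$ contains all of them. It contains $1$, because $S^n\ne0$.

A polynomial vector field $v$ acts on cycles, and $S(z)$ transforms as a two-form. So $\mathcal M$ is stable under $\sum_i(v+\operatorname{div}v)(z_i)$.

Let $p_f=\sum_if(z_i)$. The operator above sends $p_{f_1}\cdots p_{f_k}$ to $p_{\operatorname{div}v}\,p_{f_1}\cdots p_{f_k}$, plus products of $k$ power sums. Every polynomial is a divergence, so by induction on $k$ the space $\mathcal M$ contains every product of power sums. These products span the symmetric polynomials. $\square$

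Thus the glueball field and its holomorphic derivatives satisfy no polynomial relation of degree below $h$.

## 5 VY Lagrangian

Everything so far is a theorem about the classical supercharge. The passage to the quantum condensate is the physical argument of [5], which we recall with its assumptions. Relations among chiral operators are assumed to hold in every vacuum and to be power series in $\Lambda^{3h}$. Their expectation values are assumed to factorize.

The operator $S^h$ has dimension $3h$ and chiral charge $2h$. A perturbative correction to $S^h=0$ with these quantum numbers is a product of $2h$ gluinos, and so vanishes by Corollary 1. A correction of order $\Lambda^{3hn}$ multiplies an operator of dimension $3h(1-n)$, so for $n\geq 1$ only a constant at $n=1$ is possible. Hence

$$S^h=\kappa\,\Lambda^{3h},\tag{7}$$

with $\kappa$ independent of the vacuum.

The constant in (1) therefore satisfies $C^h=\kappa$ in every supersymmetric vacuum. Vacua with $C\ne0$ are found for every simple group by a weak-coupling calculation [22]. So $\kappa\ne0$, and a chirally symmetric supersymmetric vacuum is excluded, whether it is gapped or conformal.

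This separates the two kinds of zeros of the VY scalar potential. With the superpotential

$$W=hS\left(1-\log\frac{S}{\kappa^{1/h}\Lambda^3}\right),$$

the potential is proportional to $|S|^{4/3}|W'|^2$. The zeros of $W'$, over all branches, are the $h$ roots of (7). The additional zero at the origin comes from the prefactor and does not satisfy (7).

The same deformation collapses the algebra of Corollary 2. Write $S(z)=\sum_a S_az^a$ and impose $S(z)^h=\kappa\Lambda^{3h}\neq0$. Then $S_0$ is invertible, and the coefficient of $z^a$ gives $S_a=0$ successively for $a=1,2,\dots$. The infinite-dimensional algebra reduces to the functions on the $h$ values in (1).

## 6 Summary

For every semisimple gauge group, we have shown that the classical cohomology of a supercharge vanishes for $L>2d$, and we have given a complete presentation of it at $L=2d$. The result holds to all orders in derivatives and also covers the $N=4$ theory. It contains the CDSW ring, and with it the algebraic input needed to exclude the chirally symmetric vacuum, without any use of the classification of Lie algebras.

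Apart from Corollary 3, we have not determined the cohomology below the line $L=2d$. Loop corrections to $Q$ lift some classical classes [10, 12, 13], and we have not computed their action. The nonvanishing of $\kappa$ is taken from [22].

## References

1. M. Schwetz and M. Zabzine, *Gaugino condensate and Veneziano–Yankielowicz effective Lagrangian*, preprint RU-97-83 (1997).
2. A. Kovner and M. Shifman, Phys. Rev. D56 (1997) 2396.
3. G. Veneziano and S. Yankielowicz, Phys. Lett. B113 (1982) 231.
4. C. Csáki and H. Murayama, Nucl. Phys. B515 (1998) 114.
5. F. Cachazo, M. Douglas, N. Seiberg and E. Witten, JHEP 12 (2002) 071.
6. E. Witten, hep-th/0302194.
7. P. Etingof and V. Kac, math/0305175; P. Etingof, math/0312452.
8. S. Kumar, J. Amer. Math. Soc. 21 (2008) 797.
9. M. Cederwall and G. Ferretti, arXiv:2311.12119.
10. K. Budzik, D. Gaiotto, J. Kulp, B. Williams, J. Wu and M. Yu, JHEP 05 (2024) 245.
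11. C.-M. Chang and X. Yin, Phys. Rev. D88 (2013) 106005.
12. T. Kibe, S. van Leuven and K. Mathieson, arXiv:2610.22332.
13. B. Li, K. Liu and C.-M. Chang, arXiv:2611.24160.
14. S. Fishel, I. Grojnowski and C. Teleman, Ann. Math. 168 (2008) 175.
15. H. Garland and J. Lepowsky, Invent. Math. 34 (1976) 37; see also B. Kostant, Invent. Math. 158 (2004) 181.
16. C. Teleman, Commun. Math. Phys. 173 (1995) 265.
17. A. Beilinson and V. Drinfeld, *Chiral Algebras*, AMS (2004).
18. B. Feigin and A. Stoyanovsky, hep-th/9308079.
19. M. Demazure, Invent. Math. 33 (1976) 271.
20. B. Kostant, Ann. Math. 74 (1961) 329.
21. C. Bruschek, H. Mourtada and J. Schepers, arXiv:1101.4950.
22. N. Davies, T. Hollowood and V. Khoze, J. Math. Phys. 44 (2003) 3640.
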